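\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Critical indices in the bilinear Bochner-Riesz problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B15, 42B20, 42B25}
\keywords{Bilinear Bochner-Riesz means; square functions; fold singularities}

\begin{document}

\begin{abstract}
We find the least order of smoothness for which $(1-|\xi|^2-|\eta|^2)^\delta_+$ is a bilinear multiplier from $L^{p_1}(\R^n)\times L^{p_2}(\R^n)$ to $L^p(\R^n)$, $n\ge2$, in several ranges of exponents. It is $\frac n2-\frac13$ for $L^1\times L^\infty\to L^1$, it is $\max\{\frac{n-2}2,\frac14\}$ for $L^2\times L^\infty\to L^2$, and it is $n(\frac1p-1)-\frac12$ when $\frac1p\ge\frac32+\frac1{n+2}$. The last formula fails when $\frac1p<\frac32-\frac1n$. We also determine the index for all $p_1,p_2\ge2$, and for $p_1=1$ and all $p_2$. In dimensions $n\ge3$, these two complete descriptions use the recently announced local smoothing theorem for the wave equation.
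\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that the product of two Fourier series on the $n$-torus is summed over balls of $\mathbb Z^{2n}$ with Riesz weights. By transference, convergence in norm is governed by the operator
$$
S^\delta(f,g)(x)=\iint_{\R^{2n}}(1-|\xi|^2-|\eta|^2)_+^\delta\,\widehat f(\xi)\widehat g(\eta)e^{2\pi ix\cdot(\xi+\eta)}\,d\xi\,d\eta .
$$
Bernicot, Grafakos, Song and Yan \cite{BGSY} asked for which $\delta\ge0$ it is bounded from $L^{p_1}\times L^{p_2}$ to $L^p$. Here and below $n\ge2$, $1\le p_1,p_2\le\infty$ and $1/p=1/p_1+1/p_2$. The \emph{critical index} $\delta(p_1,p_2)$ is the least $\delta_0\ge0$ such that $S^\delta$ is bounded for every $\delta>\delta_0$. It is symmetric in $p_1,p_2$. We write $\beta_i=\frac{n-1}2-\frac n{p_i}$ and begin with a review of earlier work.

\begin{itemize}
\item {\it The first estimates} (Bernicot, Grafakos, Song and Yan \cite{BGSY}.) One has $\delta(2,2)=0$, $\delta(2,\infty)\le\frac{n-1}2$ and $\frac{n-1}2\le\delta(1,\infty)\le\frac n2$. For $p_1,p_2<\frac{2n}{n+1}$, Theorem 4.3 of that paper gives an upper bound which equals $n(\frac1p-1)$ near $(1,1)$ and is never smaller than that. The order $\delta>n(\frac1p-1)-\frac12$ is always necessary.

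\item {\it Exponents $p_1,p_2\ge2$} (Jeong, Lee and Vargas \cite{JLV}.) The operator is controlled by a product of two square functions. If the full conjecture for Stein's square function is granted, their theorem gives $\delta(p_1,p_2)\le(\beta_1)_++(\beta_2)_+$. In particular $\delta(p_1,p_2)=0$ when $n=2$ and $2\le p_1,p_2\le4$. They also obtain some lower bounds.

\item {\it The non-Banach range} (Liu and Wang \cite{LW}.) For $p_1\le p_2\le2$ one has $\delta(p_1,p_2)\le n(\frac1p-1)-(\frac1{p_2}-\frac12)$, and $\delta(1,p_2)\le\frac n2$ for $p_2\ge2$.

\item {\it Maximal and endpoint estimates} (see Jotsaroop and Shrivastava \cite{JS}, Choudhary and Shrivastava \cite{CS}.) To our knowledge, these later works leave the above indices unchanged for $n\ge2$.

\item {\it The linear theory.} The square function conjecture, stated as (SF) in Section \ref{sec:sf}, is a theorem for $n=2$ \cite{Ca}, \cite{LRS}. In every dimension it follows from the local smoothing theorem in the recent preprint \cite{OAI}; see also \cite{Wa}. We indicate each use of (SF).
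\end{itemize}

The new results are the following. The first four rely on published theorems only.

\begin{itemize}
\item $\delta(1,\infty)=\frac n2-\frac13$ and $\delta(1,2)=\frac n2-\frac14$. We find $\delta(1,p_2)$ for every $p_2\ge2$. (Theorem \ref{th:one}.)

\item $\delta(2,\infty)=\frac14$ if $n=2$, and $\delta(2,\infty)=\frac{n-2}2$ if $n\ge3$. (Theorem \ref{th:two}.)

\item $\delta(p_1,p_2)=n(\frac1p-1)-\frac12$ if $\frac1p\ge\frac32+\frac1{n+2}$. This equality is false if $\frac1p<\frac32-\frac1n$, so for $n\ge5$ it does not extend to all $p_1,p_2<\frac{2n}{n+1}$. (Theorem \ref{th:main}.)

\item The bound of Liu and Wang is lowered at every point of $1\le p_1,p_2\le2$ except $(1,1)$ and $(2,2)$, where it is optimal. (Corollary \ref{cor}.)

\item Under (SF), for all $p_1,p_2\ge2$,
$$\delta(p_1,p_2)=\max\big\{0,\ \beta_1+\beta_2,\ \tfrac12\beta_1,\ \tfrac12\beta_2\big\}.$$
This is below the bound of Jeong, Lee and Vargas whenever $\beta_1\beta_2<0$, and shows that their bound is optimal otherwise. (Theorem \ref{th:two}, which also covers some $p_1<2$.)

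\item Under (SF), we find $\delta(1,p_2)$ for all $1\le p_2\le\infty$. It is a piecewise linear function of $1/p_2$ with four pieces. (Theorem \ref{th:one}.)
\end{itemize}

Two geometric facts lie behind the results for $p\le 1$. As a function of $x$, the kernel of $S^\delta$ is radial about the midpoint of the two input variables, so a square function can be applied to the \emph{dual} function. Also, when $f$ is a point mass, $S^\delta(f,g)$ is an average of Helmholtz solutions in $\R^{n+1}$ restricted to a cone. The exponents $\frac13$ and $\frac14$ come from rays tangent to that cone.

\section{Notation and preliminary results}

\subsection{Notation}
We set
$$a=\frac1{p_1},\qquad b=\frac1{p_2},\qquad \nu=\frac{n-1}{2n},\qquad \phi(x,z)=\sqrt{|x|^2+|x-z|^2}.$$
The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, and $m(|D|)$ is the operator with multiplier $m(|\xi|)$. The ball of radius $r$ about the origin is $B_r$, and $\langle z\rangle=1+|z|$. We fix an operator $P$ whose multiplier is smooth, radial, equal to $1$ on $B_4$ and supported in $B_8$. The number $N$ is arbitrarily large, and $A\lessapprox B$ means that $A\le C_\eps R^\eps B$ for every $\eps>0$.

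\subsection{Criteria for boundedness}
We have $S^\delta(f,g)(x)=\iint K(x-y,x-z)f(y)g(z)\,dy\,dz$, where
$$K(X)=c_\delta|X|^{-n-\delta}J_{n+\delta}(2\pi|X|),\qquad X\in\R^{2n}.$$
By the asymptotics of Bessel functions, $K(X)$ is the sum of a bounded compactly supported function and of the terms $2R^{-\delta}\,{\rm Re}\,k(|X|)$, $R=2,4,8,\dots$, where
$$k(r)=R^{-n-1/2}e^{2\pi ir}\chi(r/R)$$
and $\chi$ stays in a bounded set of smooth functions supported in $[\frac12,2]$. Let $T_R$ be the bilinear operator with kernel $k(|X|)$. All estimates for $T_R$ will be uniform in such $\chi$. We denote by $\|T_R\|_{r_1,r_2;s}$ the best constant $A$ in
$$\|T_R(f,g)\|_{L^s(B_R)}\le A\|f\|_{r_1}\|g\|_{r_2},\qquad {\rm supp}\,f,\ {\rm supp}\,g\subseteq B_{3R}.$$
The next statement is the localization principle of \cite[Lemma 2.3]{BGSY}.

\begin{lemma}\label{le:loc}
Let $1\le r_i\le p_i$ and $s\ge p$. If $\|T_R\|_{r_1,r_2;s}\lessapprox R^\gamma$, then
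$$\delta(p_1,p_2)\le\max\Big\{0,\ \gamma+n\Big(\frac1{r_1}+\frac1{r_2}-\frac1s\Big)\Big\}.$$
\end{lemma}

\begin{proof}
Cover $\R^n$ by boundedly overlapping balls $B$ of radius $R$. On $B$, the function $T_R(f,g)$ depends only on the values of $f,g$ on $3B$. H\"older's inequality gives
$$\|T_R(f,g)\|_{L^p(B)}\lessapprox R^{\gamma+n(1/r_1+1/r_2-1/s)}\|f\|_{L^{p_1}(3B)}\|g\|_{L^{p_2}(3B)}.$$
Take the $\ell^p$ norm in $B$ and use H\"older's inequality again. The same argument at unit scale treats the compactly supported part of $K$. Finally sum in $R$, using $p$th powers if $p<1$.
\end{proof}

For $d\ge2$, the Fourier transform $m_d(|\Xi|)$ of $k(|\cdot|)$ on $\R^d$ satisfies
\begin{equation}\label{eq:m}
|m_d(\lambda)|\lesssim R^{d/2-n}(1+R|\lambda-1|)^{-N}.
\end{equation}
For $\frac12\le\lambda\le2$ this follows by inserting the Bessel asymptotics and integrating by parts in the radial variable. For other $\lambda$ the phase is not stationary.

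We call an error \emph{negligible} if it is uniformly $O(R^{-N}\|f\|_1\|g\|_1)$. Such errors do not affect the hypothesis of Lemma \ref{le:loc}. By \eqref{eq:m} with $d=2n$, the function $T_R(f,g)$ differs negligibly from both $T_R(Pf,Pg)$ and $PT_R(f,g)$.

We shall use the following variant of the reduction in \cite{JLV}. Put
$$G_Rf=\Big(\frac1R\int_{R/8}^{2R}\big|e^{-2\pi it|D|^2}Pf\big|^2dt\Big)^{1/2}.$$

\begin{lemma}\label{le:G}
Up to a negligible error, $|T_R(f,g)|\lesssim G_Rf\cdot G_Rg$.
\end{lemma}

\begin{proof}
Fourier inversion in the variable $r^2$ gives
$$k(|X|)=\int_\R\kappa(\sigma)e^{2\pi i\sigma|X|^2}d\sigma,\qquad \kappa(\sigma)=\int_0^\infty k(r)e^{-2\pi i\sigma r^2}2r\,dr .$$
Outside $I=[\frac1{8R},\frac2R]$ we have $|1-2\sigma r|\gtrsim1+R|\sigma|$ on the support of $k$, whence $\int_{\R\setminus I}|\kappa|=O(R^{-N})$. On $I$, van der Corput's lemma gives $|\kappa|\lesssim R^{1-n}$. Convolution on $\R^n$ with $e^{2\pi i\sigma|x|^2}$ is the operator $c\,\sigma^{-n/2}e^{-2\pi it|D|^2}$ with $t=1/(4\sigma)$. Apply this to $Pf$ and $Pg$, note that $|d\sigma|\approx R^{-2}dt$, and use the Cauchy-Schwarz inequality in $t$.
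\end{proof}

\subsection{Square functions}\label{sec:sf}
For $\frac{2n}{n-1}\le q<\infty$ put $\gamma_q=\frac{n-1}2-\frac nq$, and consider the estimate
\begin{equation}\tag{SF$_q$}
\Big\|\Big(\int_1^2|e^{it\sqrt{-\Delta}}f|^2dt\Big)^{1/2}\Big\|_q\le C_\eps\|f\|_{W^{\gamma_q+\eps,q}}\qquad\text{for all }\eps>0.
\end{equation}
We write (SF) for the case $q=\frac{2n}{n-1}$.

Lee, Rogers and Seeger \cite[Theorem 1.4]{LRS} proved (SF$_q$) for $q>\frac{2(n+2)}n$. Interpolation with $L^2$ gives it for $q=\frac{2(n+2)}n$, and this is (SF) when $n=2$. Theorem 1.1 of \cite{OAI} states that, for all $n\ge2$ and $q\ge\frac{2n}{n-1}$, the right side also controls $\|e^{it\sqrt{-\Delta}}f\|_{L^q(\R^n\times[1,2])}$. By H\"older's inequality in $t$, that theorem implies (SF) in every dimension.

For $L\ge1$ define
$$W_Lf=\Big(\frac1L\int_\R\big|e^{2\pi it|D|}Pf\big|^2(1+|t|/L)^{-2n}dt\Big)^{1/2}.$$
Part (i) below is a form of the multiplier inequality of Carbery, Gasper and Trebels \cite{CGT}.

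\begin{lemma}\label{le:W}
{\rm(i)} If $\|\mu^{(j)}\|_{L^2(\R)}\lesssim L^{j-1/2}$ for $0\le j\le n$, then $|\mu(|D|)Pf|\lesssim W_Lf$ pointwise.

{\rm(ii)} If {\rm(SF$_q$)} holds, then $\|W_Lf\|_q\le C_\eps L^{\gamma_q+\eps}\|f\|_q$.
\end{lemma}

\begin{proof}
(i) Write $\mu(|D|)=\int\widehat\mu(t)e^{2\pi it|D|}dt$. Apply the Cauchy-Schwarz inequality and the bound $\int|\widehat\mu(t)|^2(1+|t|/L)^{2n}dt\lesssim1/L$.

(ii) For $|t|\le1$ the kernel of $e^{2\pi it|D|}P$ has bounded $L^1$ norm. For $T\ge1$, dilation and conjugation in (SF$_q$) show that the part $T\le|t|\le2T$ contributes at most
$$CL^{-1/2}T^{1/2+\gamma_q+\eps}(1+T/L)^{-n}\|f\|_q .$$
Sum over dyadic $T$.
\end{proof}

Let $\Phi$ be a Schwartz function with $\widehat\Phi=1$ on $B_8$. Then $G_Rf\le|\Phi|*G_Rf$ and $W_Lf\le|\Phi|*W_Lf$. Hence an $L^r$ norm of either function controls its $L^s$ norms for all $s\ge r$. We refer to this as Bernstein's inequality.

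\section{Estimates for the dyadic pieces}

\subsection{Off-diagonal estimates}
Bounds from $L^r$ to $L^s$ for related square functions were derived from the Stein-Tomas theorem in \cite{JLV}. We need a range which takes small frequencies into account. Let $\mathcal Q$ be the closed convex quadrilateral with vertices $(\nu,\nu)$, $(\frac12,\frac12)$, $(1,0)$ and $(\frac12,\frac12-\frac1n)$.

\begin{proposition}\label{pr:G}
Assume {\rm(SF)}. If $(u,v)\in\mathcal Q$, then
$$\|G_Rf\|_{1/v}\lessapprox R^{-n(u-v)/2}\|f\|_{1/u}.$$
\end{proposition}

\begin{proof}
By the vector-valued Riesz-Thorin theorem it is enough to treat the vertices. At $(\frac12,\frac12)$ use Plancherel's theorem. At $(1,0)$ use the bound $Ct^{-n/2}$ for the Schr\"odinger kernel.

Next let $r>2$ and $\frac2r+\frac ns=\frac n2$. The Strichartz estimate \cite{KT} bounds the $L^r_tL^s_x$ norm of $e^{-2\pi it|D|^2}f$ by $C\|f\|_2$. Minkowski's and H\"older's inequalities then give $\|G_Rf\|_s\lesssim R^{-1/r}\|f\|_2$. Taking $r$ close to $2$ and using Bernstein's inequality, we obtain the vertex $(\frac12,\frac12-\frac1n)$.

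For $(\nu,\nu)$, split the multiplier of $P$ dyadically into $O(\log R)$ smooth pieces. One is supported in $|\xi|\lesssim R^{-1/2}$. The others have the form $\psi(|\xi|/s)$, with $\psi$ supported in $[1,4]$ and $R^{-1/2}\le s\le2$. For the first piece, the kernels are dominated by $CR^{-n/2}(1+R^{-1/2}|x|)^{-n-1}$ uniformly in $t\le2R$, so this piece is bounded on $L^{1/\nu}$.

For any other piece, a dilation reduces matters to $s=1$, with $R$ replaced by $L=Rs^2\ge1$. By duality in $t$, the square function is then the supremum of $|\mu(|D|)Pf|$ over
$$\mu(\varrho)=L^{-1/2}\psi(\varrho)\int_{L/8}^{2L}w(t)e^{-2\pi it\varrho^2}dt,\qquad\|w\|_2=1 .$$
Plancherel's theorem in $\varrho^2$ gives $\|\mu^{(j)}\|_2\lesssim L^{j-1/2}$. Lemma \ref{le:W} with $q=1/\nu$, for which $\gamma_q=0$, completes the proof.
\end{proof}

The next estimate does not need (SF).

\begin{proposition}\label{pr:222}
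If $n\ge3$ and $2\le s\le\infty$, then $\|T_R\|_{2,2;s}\lesssim R^{-1}$.
\end{proposition}

\begin{proof}
We estimate $T_R(Pf,Pg)$ on $\R^n$. Its spectrum is bounded, so we may take $s=2$. Let $A_j=\{\xi\in B_8:j\le R|\xi|^2<j+1\}$, $F_j=|\widehat f\,|\one_{A_j}$ and $H_l=|\widehat g|\one_{A_l}$. By \eqref{eq:m},
$$\|T_R(Pf,Pg)\|_2\lesssim\sum_{j,l}(1+|j+l-R|)^{-N}\|F_j*H_l\|_2 .$$
The terms with $j+l<R/2$ contribute $O(R^{-1}\|f\|_2\|g\|_2)$ by Young's inequality. By Schur's test, it remains to show that $\|F_j*H_l\|_2\lesssim R^{-1}\|F_j\|_2\|H_l\|_2$ when $j+l\ge R/2$.

Cut both functions into boundedly many pieces $F,H$ supported in narrow sectors. Since $H$ is real, reflecting it in the origin does not change $\|F*H\|_2$. We may therefore assume that $\xi\cdot\eta\ge-\frac12|\xi||\eta|$ on the supports, and then $|\xi+\eta|\ge\frac12$. By the Cauchy-Schwarz inequality,
$$\|F*H\|_2^2\le\sup_{|\zeta|\ge1/2}|A_j\cap(\zeta-A_l)|\ \|F\|_2^2\|H\|_2^2 .$$
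Take $\zeta$ along $e_1$ and write $\xi=(\xi_1,\xi')$. On the intersection, the identity $|\xi|^2-|\zeta-\xi|^2=2\xi_1|\zeta|-|\zeta|^2$ confines $\xi_1$ to an interval of length $O(1/R)$. For fixed $\xi_1$, the number $|\xi'|^2$ lies in an interval of length $1/R$. As $n-1\ge2$, such $\xi'$ form a set of measure $O(1/R)$. The intersection thus has measure $O(R^{-2})$.
\end{proof}

\subsection{A square function estimate for the dual variable}

\begin{proposition}\label{pr:mid}
If {\rm(SF$_q$)} holds and $a+b\ge2-\frac1q$, then $\|T_R\|_{p_1,p_2;1}\lessapprox R^{-1/2}$.
\end{proposition}

\begin{proof}
Since
$$|x-y|^2+|x-z|^2=2\Big|x-\frac{y+z}2\Big|^2+\frac{|y-z|^2}2,$$
the kernel is a radial function of $x-\frac{y+z}2$. Its Fourier transform in that variable is $\mu(|\zeta|)$, where
$$\mu(\varrho)=R^{-1/2}\int_{\R^n}e^{2\pi iR(\Psi(w)-\varrho w_1)}\chi(\Psi(w))\,dw,\qquad\Psi(w)=\sqrt{2|w|^2+\tau^2},$$
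and $\tau=|y-z|/(\sqrt2R)$. We claim that, uniformly in $\tau$,
\begin{equation}\label{eq:mu}
\|\mu\|_{L^2(\R)}\lesssim R^{-(n+1)/2}.
\end{equation}
Plancherel's theorem on $\R^n$ gives $\int|\mu(\varrho)|^2|\varrho|^{n-1}d\varrho\lesssim R^{-n-1}$, which handles $|\varrho|\ge\frac12$. Let $|\varrho|\le\frac12$. Where $|\nabla\Psi|\ge1$, the phase is not stationary. Since $|\nabla\Psi|^2=2(1-\tau^2/\Psi^2)$, we have $\tau\approx1$ on the rest of the support. There the eigenvalues $2/\Psi$ and $2\tau^2/\Psi^3$ of the Hessian are comparable to $1$. Stationary phase gives $|\mu(\varrho)|\lesssim R^{-(n+1)/2}$, and \eqref{eq:mu} follows.

As $\widehat\mu$ is supported in $[-2R,2R]$, the function $R^{n/2}\mu$ satisfies the hypothesis of Lemma \ref{le:W}(i) with $L=R$. Hence, for $|h|\le\one_{B_R}$,
\begin{align*}
\Big|\int T_R(f,g)\,Ph\,dx\Big|&\lesssim R^{-n/2}\iint|f(y)||g(z)|\,W_Rh\Big(\frac{y+z}2\Big)dy\,dz\\
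&\lesssim R^{-n/2}\big\||f|*|g|\big\|_r\|W_Rh\|_{r'},
\end{align*}
where $\frac1r=a+b-1$. Young's inequality bounds the first norm by $\|f\|_{p_1}\|g\|_{p_2}$. Since $r'\ge q$, Bernstein's inequality and Lemma \ref{le:W}(ii) give
$$\|W_Rh\|_{r'}\lessapprox R^{\gamma_q}\|h\|_q\lesssim R^{(n-1)/2}.$$
This proves the bound for $PT_R(f,g)$, and so for $T_R(f,g)$.
\end{proof}

\subsection{Restriction to a cone}
For a function $F$ on $\Sp^n\subset\R^{n+1}$, let $\mathcal EF(X)=\int_{\Sp^n}e^{2\pi iX\cdot\theta}F(\theta)\,d\theta$.

We use the following restriction theorem, due to Tataru \cite{Ta}, Burq, G\'erard and Tzvetkov \cite{BGT} and Hu \cite{Hu}. On a compact Riemannian manifold, an $L^2$-normalized eigenfunction of the Laplacian with eigenvalue $-\lambda^2$ has $L^2$ norm $O((1+\lambda)^{1/6})$ on any compact smooth hypersurface with definite second fundamental form.

\begin{lemma}\label{le:cone}
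For smooth $F$ we have
$$\int_{\R^n}|\mathcal EF(x,|x|)|^2\,\frac{dx}{|x|}\lesssim\|F\|^2_{H^{-1/3}(\Sp^n)}.$$
\end{lemma}

\begin{proof}
Expand $F=\sum_\ell F_\ell$ in spherical harmonics. For $\Theta\in\Sp^n$,
$$\mathcal EF(\rho\Theta)=2\pi\rho^{-(n-1)/2}\sum_\ell i^\ell J_{\ell+(n-1)/2}(2\pi\rho)F_\ell(\Theta).$$
Let $\Gamma=\{\Theta\in\Sp^n:\Theta_{n+1}=1/\sqrt2\}$. The integral in the lemma is a constant multiple of
$$\int_\Gamma\int_0^\infty\Big|\sum_\ell i^\ell J_{\ell+(n-1)/2}(2\pi\rho)F_\ell(\Theta)\Big|^2\frac{d\rho}\rho\,d\Theta .$$
For $\alpha,\alpha'>0$, the integral $\int_0^\infty J_\alpha J_{\alpha'}\,d\rho/\rho$ equals $1/(2\alpha)$ if $\alpha=\alpha'$, and vanishes if $\alpha-\alpha'$ is a nonzero even integer \cite[\S13.41]{Wat}. Separating even and odd $\ell$, we bound the last display by
$$C\sum_\ell(1+\ell)^{-1}\|F_\ell\|^2_{L^2(\Gamma)}.$$
The small sphere $\Gamma$ has definite second fundamental form in $\Sp^n$. Thus $\|F_\ell\|^2_{L^2(\Gamma)}\lesssim(1+\ell)^{1/3}\|F_\ell\|_2^2$, and the lemma follows.
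\end{proof}

We shall also need the mixed Hessian $H=(\partial_{x_i}\partial_{z_j}\phi)$. From $\nabla_x\phi=(2x-z)/\phi$ and $\nabla_z\phi=(z-x)/\phi$ we find
\begin{equation}\label{eq:H}
H=-\frac1\phi\Big(I+\frac{(2x-z)(z-x)^{T}}{\phi^2}\Big),\qquad\det H=(-1)^n\frac{x\cdot z}{\phi^{n+2}}.
\end{equation}
When $x\cdot z=0$, the matrix $H$ has corank one, with $H(2x-z)=0$ and $(z-x)^TH=0$.

\begin{proposition}\label{pr:fold}
Let $q_0=\frac{6n}{3n-2}$. Then $\|T_R\|_{1,2;1}\lesssim R^{-1/4}$ and $\|T_R\|_{1,q_0;1}\lessapprox1$.
\end{proposition}

\begin{proof}
By Minkowski's inequality and translation invariance, it suffices to prove the corresponding $L^2\to L^1$ and $L^{q_0}\to L^1$ bounds for
$$Ag(x)=\int k(\phi(x,z))g(z)\,dz .$$
Its kernel vanishes unless $|x|\le2R$ and $|z|\le4R$, so we take $g$ supported in $B_{4R}$.

\smallskip\noindent{\it Step 1: the $L^2$ estimate.} Greenleaf and Seeger \cite[Theorem 2.1]{GS} proved the following. An operator on $\R^n$ with kernel $e^{iR\phi(x,z)}$ times a smooth cutoff has $L^2$ norm $O(R^{-n/2+1/4})$, provided that one of the maps $(x,z)\mapsto(x,\nabla_x\phi)$ and $(x,z)\mapsto(z,\nabla_z\phi)$ has at most fold singularities.

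On the singular set $x\cdot z=0$ we have
$$(2x-z)\cdot\nabla_z(x\cdot z)=2|x|^2,\qquad(z-x)\cdot\nabla_x(x\cdot z)=|z|^2 .$$
By \eqref{eq:H}, the first map has only folds where $x\ne0$, and the second has only folds where $z\ne0$. These two sets cover the support of $\chi(\phi)$. A partition of unity and a dilation give $\|Ag\|_2\lesssim R^{-n/2-1/4}\|g\|_2$. Hence $\|Ag\|_1\lesssim R^{-1/4}\|g\|_2$.

\smallskip\noindent{\it Step 2: a weighted estimate.} We show that for each fixed $c>0$,
\begin{equation}\label{eq:wt}
\|Ag\|_{L^2(|x|\ge cR)}\lesssim R^{-n/2}\|\langle z\rangle^{-1/3}g\|_2 .
\end{equation}
Observe that $\phi(x,z)=|Y|$, where $Y=(x,|x|)-(z,0)\in\R^{n+1}$, and that $Y_{n+1}\ge cR$. We represent $k(|Y|)$ as the inverse Fourier transform of $m_{n+1}(|\Xi|)$.

Let $\psi\in C_c^\infty(-\frac c8,\frac c8)$ equal $1$ near $0$. The contribution of $m_{n+1}(|\Xi|)\psi(\Xi_{n+1})$ is
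$$\int k(|(Y',u)|)\,\check\psi(Y_{n+1}-u)\,du .$$
Up to $O(R^{-N})$ we may restrict smoothly to $u\ge cR/2$, where $\partial_u|(Y',u)|\ge c/4$. Writing $\check\psi$ as a Fourier integral and integrating by parts in $u$, we see that this contribution is $O(R^{-N})$. By \eqref{eq:m}, so is the contribution of $|\Xi|\notin[\frac12,2]$. In polar coordinates we obtain
$$Ag(x)=\int_{1/2}^2m_{n+1}(\lambda)\lambda^n\,\mathcal EF_\lambda(\lambda x,\lambda|x|)\,d\lambda+O(R^{-N}\|g\|_1),$$
where $F_\lambda(\theta)=(1-\psi(\lambda\theta_{n+1}))\,\widehat g(\lambda\theta')$ and $\theta=(\theta',\theta_{n+1})$.

The function $F_\lambda$ vanishes near the equator, and $\theta\mapsto\theta'$ is a chart on each open hemisphere. Therefore
$$\|F_\lambda\|_{H^{-1/3}(\Sp^n)}\lesssim\|\widehat g\|_{H^{-1/3}(\R^n)}\approx\|\langle z\rangle^{-1/3}g\|_2 .$$
Moreover $\int|m_{n+1}(\lambda)|d\lambda\lesssim R^{-(n+1)/2}$. Lemma \ref{le:cone}, used on $|x|\le2R$, costs a factor $R^{1/2}$ and gives \eqref{eq:wt}.

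\smallskip\noindent{\it Step 3: the region $|x|\le R/10$.} Here the kernel vanishes unless $|z|\ge R/4$. Since $\phi(z/\sqrt2,\sqrt2x)=\phi(x,z)$, the transpose of \eqref{eq:wt} yields
$$\|\langle x\rangle^{1/3}Ag\|_{L^2(B_{R/10})}\lesssim R^{-n/2}\|g\|_2 .$$
By the Cauchy-Schwarz inequality, $\|Ag\|_{L^1(B_{R/10})}\lesssim R^{-1/3}\|g\|_2$. Together with \eqref{eq:wt}, this gives
$$\|Ag\|_1\lesssim\|\langle z\rangle^{-1/3}g\|_2\le\|\langle z\rangle^{-1/3}\|_{L^{3n}(B_{4R})}\|g\|_{q_0}\lessapprox\|g\|_{q_0}.\qedhere$$
\end{proof}

\section{Bounds for bilinear Bochner-Riesz means}

We first collect necessary conditions. Set
\begin{align*}
\delta_1&=n-1-n(a+b), & \delta_4&=n(a-1)+\tfrac n2-\tfrac13,\\
\delta_2&=\tfrac{n-1}4-\tfrac{nb}2, & \delta_5&=n(a-1)+\tfrac{3n-2}8+\tfrac{nb}4,\\
\delta_3&=n-\tfrac32-(n-1)a-nb, & \delta_6&=n(a-1)+\tfrac{n-1}4+\tfrac{nb}2,
\end{align*}
and $\delta_7=n(a+b-1)-\frac12$.

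\begin{proposition}\label{pr:nec}
Let $\delta\ge0$. If $S^\delta$ is bounded from $L^{p_1}\times L^{p_2}$ to $L^p$, then $\delta\ge\delta_j$ for $1\le j\le7$.
\end{proposition}

\begin{proof}
The case $j=7$ is \cite[Proposition 4.2]{BGSY}. Put $\Delta=n+\frac12+\delta$. For some constants $C\ne0$ and $\vartheta$,
\begin{equation}\label{eq:K}
K(X)=C|X|^{-\Delta}\big(\cos(2\pi|X|-\vartheta)+O(|X|^{-1})\big).
\end{equation}
For large $R$, let $V$ be the bilinear operator with kernel
$$C^{-1}e^{i\vartheta}R^\Delta\big\{K(X)+iK\big((1-\tfrac1{4R})X\big)\big\}.$$
By dilation invariance, $V$ has norm $O(R^\Delta)$. By \eqref{eq:K}, its kernel is within $\frac1{10}$ of $e^{2\pi i|X|}$ on a shell $||X|-R|\le c_0R$, where $c_0>0$ is fixed.

Let $c$ be a constant much smaller than $c_0$. Suppose that, for all $y\in E$ and $z\in F$, the point $X=(x-y,x-z)$ lies in the shell and $|X|=\alpha_1(y)+\alpha_2(z)+\alpha_3+O(c)$. Then
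\begin{equation}\label{eq:test}
{\rm Re}\,\Big[e^{-2\pi i\alpha_3}V\big(e^{-2\pi i\alpha_1}\one_E,\,e^{-2\pi i\alpha_2}\one_F\big)(x)\Big]\ge\tfrac12|E||F|.
\end{equation}
Below, the $\eps_j$ and $\eps_\theta$ are independent random signs.

\smallskip\noindent{\it Case $j=1$.} We may assume $p\ge1$, as otherwise $\delta_1<0$. For integers $0\le l\le cR^{1/2}$ let
\begin{align*}
E_l&=\{y:0\le|y|^2-R^2/2-lR^{3/2}\le cR^{3/2}\},\\
F_l&=\{z:0\le|z|^2-R^2/2+lR^{3/2}\le cR^{3/2}\}.
\end{align*}
These sets have measure $\approx R^{n-1/2}$. For $|x|\le c$ and $(y,z)\in E_l\times F_l$,
$$|X|=\frac R2+\frac{|y|^2+|z|^2}{2R}+O(c).$$
Let $f_l,g_l$ be the corresponding functions in \eqref{eq:test}. The expectation of $V(\sum\eps_lf_l,\sum\eps_lg_l)$ is $\sum V(f_l,g_l)$, which has modulus $\gtrsim R^{2n-1/2}$ on $B_c$. Hence $R^{2n-1/2}\lesssim R^{\Delta+n(a+b)}$, which gives $\delta\ge\delta_1$.

\smallskip\noindent{\it Case $j=2$.} We may assume $p<\infty$, as otherwise $\delta_2\le\delta_1$. Let $E=B_{cR^{1/2}}$. For $\theta$ in a maximal $R^{-1/2}$-separated subset of $\Sp^{n-1}$, consider the disjoint tubes
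$$F_\theta=\{z:|z\cdot\theta-R|\le cR,\ |z-(z\cdot\theta)\theta|\le cR^{1/2}\}.$$
For $x,y\in E$ and $z\in F_\theta$ we have $|X|=\theta\cdot(z-x)+O(c)$. Take $f=\one_E$ and $g(z)=\sum\eps_\theta e^{-2\pi i\theta\cdot z}\one_{F_\theta}(z)$. Khintchine's inequality and \eqref{eq:test} give
$$R^{n+\frac12+\frac{n-1}4+\frac{n(a+b)}2}\lesssim R^{\Delta+\frac{na}2+nb},$$
that is, $\delta\ge\delta_2$.

\smallskip\noindent{\it Case $j=3$.} Take $E=\{y:||y|-R/\sqrt2|\le c\}$ and $F=\{z:||z|-R/\sqrt2|\le cR\}$. For $|x|\le c$ we have $|X|=\sqrt{R^2/2+|z|^2}+O(c)$. Thus $R^{2n-1}\lesssim R^{\Delta+(n-1)a+nb}$, that is, $\delta\ge\delta_3$.

\smallskip\noindent{\it Cases $j=4,5,6$.} We may assume $a>0$, as otherwise these $\delta_j$ are negative. Fix $f=\one_{B_c}$. Suppose that $Q_1\subset\{|x|\approx R\}$ and $Q_2\subset\{|z|\approx\rho\}$, where $\rho\lesssim R$, satisfy
\begin{equation}\label{eq:pair}
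|\phi-R|\le c_0R/2,\qquad\phi(x,z)=\alpha(x)+\alpha'(z)+O(c)\qquad\text{on }Q_1\times Q_2 .
\end{equation}
We claim that
\begin{equation}\label{eq:pack}
|Q_2|\,R^{n(a+b)}\lessapprox R^\Delta M^{1/2}\rho^{nb},\qquad M=\max\Big\{1,\frac{R^n|Q_2|}{\rho^n|Q_1|}\Big\}.
\end{equation}

To prove this, take $J=\lceil R^n/|Q_1|\rceil$ independent copies $(Q_1^l,Q_2^l)=(\lambda OQ_1,\lambda OQ_2)$, with $O$ uniformly distributed in $SO(n)$ and $\lambda$ in $[1,1+c_0/4]$. The phase $\phi$ is rotation invariant and homogeneous. So \eqref{eq:test} provides $g_l$ with $|g_l|=\one_{Q_2^l}$ and $|V(f,g_l)|\gtrsim|Q_2|$ on $Q_1^l$. Let $g=\sum\eps_lg_l$.

The probability that $x\in Q_1^l$ is $O(|Q_1|R^{-n})$, vanishes unless $|x|\approx R$, and has integral at least $|Q_1|$. It is therefore comparable to $1/J$ on a set of measure $\approx R^n$. Each point of this set lies in some $Q_1^l$ with probability $\gtrsim1$. By Khintchine's inequality,
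$$\mathbb E\|V(f,g)\|_p^p\gtrsim|Q_2|^pR^n .$$
Similarly, the probability that $z\in Q_2^l$ is $O(|Q_2|\rho^{-n})$ and vanishes unless $|z|\approx\rho$. So $\sum_l\one_{Q_2^l}(z)$ is a binomial variable with mean $O(M)$. Khintchine's inequality gives $\mathbb E\|g\|_q^q\lesssim M^{q/2}\rho^n$ for each finite $q$. Taking $q=p_2\ge p$ proves \eqref{eq:pack} when $p_2<\infty$. When $p_2=\infty$, use $V(f,g)=V(f,Pg)$ and $\|Pg\|_\infty\lesssim\|g\|_q$ with $q$ large.

We now choose $Q_1$ and $Q_2$ in three ways.

(a) We use the usual test boxes for a two-sided fold; compare \cite{PS}. Let $x_0=Re_1/\sqrt3$ and $z_0=Re_2/\sqrt3$. Let $Q_1$ and $Q_2$ be cylinders of length $cR^{2/3}$ and radius $cR^{1/2}$, centered at $x_0$ and $z_0$, with axes parallel to $z_0-x_0$ and $2x_0-z_0$ respectively. With $u=x-x_0$ and $w=z-z_0$, the expression $\phi(x,z)-\phi(x,z_0)-\phi(x_0,z)+\phi(x_0,z_0)$ equals
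$$u^TH(x_0,z_0)w+O\big(R^{-2}|u||w|(|u|+|w|)\big).$$
This is $O(c)$, because $H(x_0,z_0)=O(1/R)$ and the two axes are its left and right null directions. Here $\rho=R$, $M=1$ and $|Q_2|\approx R^{(n-1)/2+2/3}$. Then \eqref{eq:pack} gives $\delta\ge\delta_4$.

(b) Let $z_0=R^{3/4}e_2$, $Q_2=z_0+B_{cR^{1/2}}$ and
$$Q_1=z_0+\{(t,w)\in\R\times\R^{n-1}:|t-R/\sqrt2|\le cR,\ |w|\le R^{1/2}\}.$$
On $Q_1\times Q_2$ we have $\phi^2=2t^2+O(R^{3/2})$ and $z-x=-te_1+O(R^{1/2})$. Thus $\nabla_z\phi=-e_1/\sqrt2+O(R^{-1/2})$, which implies \eqref{eq:pair}. Here $\rho=R^{3/4}$, $M\approx R^{(n-2)/4}$ and $|Q_2|\approx R^{n/2}$. This gives $\delta\ge\delta_5$.

(c) Let
\begin{align*}
Q_1&=\{x:|x_1-R/\sqrt2|\le cR,\ |x'|\le R^{3/4}\},\\
Q_2&=\{z:cR^{1/2}\le z_1\le2cR^{1/2},\ |z'|\le cR^{1/4}\}.
\end{align*}
Then
$$\phi=\sqrt2|x|-\frac{x\cdot z}{\sqrt2|x|}+O(|z|^2/R)=\sqrt2|x|-\frac{z_1}{\sqrt2}+O(c).$$
Here $\rho=R^{1/2}$, $M\approx1$ and $|Q_2|\approx R^{(n+1)/4}$. This gives $\delta\ge\delta_6$.
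\end{proof}

\subsection{Main result in the non-Banach range}

\begin{theorem}\label{th:main}
{\rm(i)} We have
$$\delta(p_1,p_2)=n\Big(\frac1p-1\Big)-\frac12\qquad\text{if}\quad\frac1p\ge\frac32+\frac1{n+2}.$$
Under {\rm(SF)}, the same holds if $\frac1p\ge\frac32+\frac1{2n}$.

{\rm(ii)} We have $\delta(p_1,p_2)>n(\frac1p-1)-\frac12$ if $\max\{p_1,p_2\}>\frac{2n}{n+1}$, and also if $\frac1p<\frac32-\frac1n$.
\end{theorem}

\begin{proof}
The lower bound in (i) is $\delta_7$. The upper bound follows from Lemma \ref{le:loc} and Proposition \ref{pr:mid}, with $q=\frac{2(n+2)}n$ or $q=\frac{2n}{n-1}$.

For the first assertion of (ii), use symmetry and note that $\delta_6>\delta_7$ when $b<\frac{n+1}{2n}$. The second assertion is trivial if $p\ge1$. Otherwise it follows from the next lemma.
\end{proof}

The example below exploits the many additive coincidences among lattice points on a paraboloid, which are familiar from discrete restriction theory \cite{Bo}.

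\begin{lemma}
There is $c_n>0$ with the following property. If $p<1$ and $S^\delta$ is bounded, then $\delta\ge\delta_7+c_n(\frac32-\frac1n-\frac1p)$.
\end{lemma}

\begin{proof}
Let $M$ be a large integer, let $\Lambda=\{\frac1M,\frac2M,\dots,1\}^n$, and let $\varphi$ be the kernel of $P$. For $R\ge M$, the function $f=\sum_{y\in\Lambda}\varphi(\cdot-Ry)$ satisfies $\|f\|_r\lesssim M^{n/r}$ for $1\le r\le\infty$.

For $y,z\in\Lambda$, the distance $|(x-y,x-z)|$ depends only on $x$ and on $\omega=(y+z,|y|^2+|z|^2)$. Call it $\phi_\omega(x)$. There are $O(M^{n+2})$ values of $\omega$, and their multiplicities $N_\omega$ add up to $M^{2n}$. Hence
$$\Theta^2:=\sum_\omega N_\omega^2\gtrsim M^{3n-2}.$$
On $B=3e_1+B_1$ we have $\phi_\omega\approx1$. By \eqref{eq:K},
\begin{gather*}
S^\delta(f,f)(Rx)=CR^{-\Delta}\big(\Sigma(R,x)+O(M^{2n}/R)\big),\\
\Sigma(R,x)=\sum_\omega N_\omega\,\phi_\omega(x)^{-\Delta}\cos(2\pi R\phi_\omega(x)-\vartheta).
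\end{gather*}

The functions $\phi_\omega$ are linearly independent on $B$. Indeed, on a generic line through $B$, their squares are distinct positive quadratics with the same leading coefficient. These have pairwise disjoint pairs of nonreal roots. Analytic continuation around one root changes the sign of exactly one $\phi_\omega$.

Call a quadruple $(\omega_1,\dots,\omega_4)$ \emph{unpaired} if some value occurs in it an odd number of times. For such a quadruple, none of the eight functions $\phi_{\omega_1}\pm\phi_{\omega_2}\pm\phi_{\omega_3}\pm\phi_{\omega_4}$ vanishes identically on $B$. Their product is a form of degree $4$ in the $\phi_{\omega_i}^2$ with integer coefficients. So $M^8$ times the product is a nonzero polynomial in $x$, of degree at most $8$, with integer coefficients. By the Remez inequality \cite{BG}, such a polynomial has modulus less than $\eta$ on a subset of $B$ of measure $O(\eta^{1/8})$.

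There are $O(M^{4(n+2)})$ quadruples, and each factor is bounded. Hence there are $A=A(n)$ and a set $B'\subset B$ with $|B'|\ge|B|/2$ on which
$$|\phi_{\omega_1}\pm\phi_{\omega_2}\pm\phi_{\omega_3}\pm\phi_{\omega_4}|\ge M^{-A}\qquad\text{for all unpaired quadruples.}$$
In particular $|\phi_\omega-\phi_{\omega'}|\ge M^{-A}$ on $B'$ when $\omega\neq\omega'$.

Let $R_0=M^{A+8n}$, fix $x\in B'$, and average over $R\in[R_0,2R_0]$. The off-diagonal terms of $\Sigma^2$ and the unpaired terms of $\Sigma^4$ contribute $O(M^{8n+A}/R_0)=O(1)$ in total. So the mean of $\Sigma^2$ is $\approx\Theta^2$, and the mean of $\Sigma^4$ is $O(\Theta^4)$. By H\"older's inequality, the mean of $|\Sigma|^p$ is $\gtrsim\Theta^p$. Integrating over $B'$ and using the boundedness of $S^\delta$, we get
$$R_0^{n/p-\Delta}M^{3n/2-1}\lesssim M^{n/p}.$$
Letting $M\to\infty$ proves the lemma with $c_n=n/(A+8n)$.
\end{proof}

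\subsection{Study of particular ranges}

\subsubsection{The point $(2,\infty,2)$ and the range $p_1,p_2\ge2$}

\begin{theorem}\label{th:two}
{\rm(i)} If $n\ge3$ and $p\ge2$, then $\delta(p_1,p_2)=n-1-\frac np$.

{\rm(ii)} Assume {\rm(SF)}, which is known to hold when $n=2$. Let $p_1\le p_2$, and suppose that $p_1\ge2$ or $\frac2{p_1}+\frac1{p_2}\le\frac{3n-1}{2n}$. Then
$$\delta(p_1,p_2)=\max\Big\{0,\ n-1-\frac np,\ \frac{n-1}4-\frac n{2p_2},\ n-\frac32-\frac{n-1}{p_1}-\frac n{p_2}\Big\}.$$
The last entry may be omitted when $p_1\ge2$.
\end{theorem}

\begin{proof}
The lower bounds are $\delta_1,\delta_2,\delta_3$, and $\delta_3\le\delta_1$ when $a\le\frac12$. The upper bound in (i) follows from Proposition \ref{pr:222} with $s=p$ and Lemma \ref{le:loc}.

We turn to the upper bound in (ii). If $\nu\le b\le a\le\frac12$, then $(a,a)$ and $(b,b)$ lie in $\mathcal Q$. Lemma \ref{le:G} and Proposition \ref{pr:G} give $\|T_R\|_{p_1,p_2;p}\lessapprox1$, so the index is $0$.

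In all remaining cases $d:=\nu-b\ge0$. Let $(u,v)\in\mathcal Q$ with $u\ge a$, and put $\frac1s=\min\{a+b,v+\nu\}$. Apply Proposition \ref{pr:G} to $f$ at $(u,v)$ and to $g$ at $(\nu,\nu)$. With Lemma \ref{le:G} and the inequalities of H\"older and Bernstein, this gives
$$\|T_R\|_{1/u,1/\nu;s}\lessapprox R^{-n(u-v)/2}.$$
Lemma \ref{le:loc} then yields
\begin{equation}\label{eq:uv}
\delta(p_1,p_2)\le\max\Big\{\frac n2(u-v),\ \frac n2(u+v)+n(d-a)\Big\}.
\end{equation}

If $a\le\nu$, take $u=v=\nu$. The right side of \eqref{eq:uv} is $\max\{0,\delta_1\}$.

If $a\ge\nu$, take $u=a$ and $v=\max\{a-d,\ell(a)\}$, where $\ell$ describes the lower boundary of $\mathcal Q$:
$$\ell(a)=2\nu-a\quad\text{for }a\le\tfrac12,\qquad\ell(a)=\tfrac{n-2}n(1-a)\quad\text{for }a\ge\tfrac12 .$$
Our hypothesis gives $a-d\le\min\{a,1-a\}$, so $(u,v)\in\mathcal Q$. The first entry in \eqref{eq:uv} is at most $nd/2=\delta_2$. The second equals $\delta_2$, $\delta_1$ or $\delta_3$, according as $v$ equals $a-d$, $2\nu-a$ or $\frac{n-2}n(1-a)$.
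\end{proof}

\subsubsection{The point $(1,\infty,1)$ and the edge $p_1=1$}

\begin{theorem}\label{th:one}
For $2\le p_2\le\infty$, and under {\rm(SF)} for all $1\le p_2\le\infty$,
$$
\delta(1,p_2)=\begin{cases}
\frac n2-\frac13, & 0\le\frac1{p_2}\le\frac12-\frac1{3n},\\[4pt]
\frac{3n-2}8+\frac n{4p_2}, & \frac12-\frac1{3n}\le\frac1{p_2}\le\frac12,\\[4pt]
\frac{n-1}4+\frac n{2p_2}, & \frac12\le\frac1{p_2}\le\frac12+\frac1{2n},\\[4pt]
\frac n{p_2}-\frac12, & \frac12+\frac1{2n}\le\frac1{p_2}\le1 .
\end{cases}
$$
\end{theorem}

\begin{proof}
The four expressions are $\delta_4,\dots,\delta_7$ at $a=1$, so they are lower bounds.

For the upper bounds, Lemma \ref{le:loc} turns an estimate $\|T_R\|_{1,r;1}\lessapprox R^\gamma$, $r\le p_2$, into $\delta(1,p_2)\le\gamma+n/r$. Proposition \ref{pr:fold} provides $\gamma=0$ at $\frac1r=\frac12-\frac1{3n}$, which gives the first line. It also provides $\gamma=-\frac14$ at $\frac1r=\frac12$. Under (SF), Proposition \ref{pr:mid} provides $\gamma=-\frac12$ for $\frac1r\ge\frac12+\frac1{2n}$, which gives the last line. The two middle lines follow by applying the Riesz-Thorin theorem in $g$ between consecutive points and taking $r=p_2$.
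\end{proof}

\subsection{Interpolation}

\begin{corollary}\label{cor}
Let $\kappa=\frac1{n+2}$, or let $\kappa=\frac1{2n}$ under {\rm(SF)}. For $1\le p_1\le p_2\le2$,
$$\delta(p_1,p_2)\le n\Big(\frac1p-1\Big)-\min\Big\{\frac12,\ \frac{a+b-1}{1+2\kappa},\ \frac{a-\frac12}2+\frac{b-\frac12}{4\kappa}\Big\}.$$
\end{corollary}

\begin{proof}
We have $\|T_R\|_{p_1,p_2;1}\lessapprox R^{-\sigma}$ in the following cases:
\begin{itemize}
\item $\sigma=0$ at $(a,b)=(\frac12,\frac12)$, by Lemma \ref{le:G} and Plancherel's theorem;
\item $\sigma=\frac14$ at $(1,\frac12)$, by Proposition \ref{pr:fold};
\item $\sigma=\frac12$ when $a+b\ge\frac32+\kappa$, by Proposition \ref{pr:mid}.
\end{itemize}
Apply bilinear complex interpolation on two triangles. Both have vertices at $(\frac12,\frac12)$ and $(1,\frac12+\kappa)$. The third vertex is $(\frac12+\kappa,1)$ for one and $(1,\frac12)$ for the other. The resulting values of $\sigma$ are the second and third entries of the minimum. Now use Lemma \ref{le:loc}.
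\end{proof}

Since $\kappa\le\frac14$, the minimum exceeds the quantity $b-\frac12$ of \cite{LW}, except at $(p_1,p_2)=(1,1)$ and $(2,2)$.

\section{Concluding remarks}

The problem is not settled for all exponents. Even under (SF), we do not determine $\delta(p_1,p_2)$ when $p_1\le p_2$ and
$$1<p_1<2,\qquad\frac2{p_1}+\frac1{p_2}>\frac{3n-1}{2n},\qquad\frac1p<\frac32+\frac1{2n}.$$
Theorem \ref{th:main} locates the threshold in $1/p$ for the formula $n(\frac1p-1)-\frac12$ to within $O(1/n)$, and it would be interesting to find its exact position on the diagonal $p_1=p_2$. Finally, wherever we have computed the index, $S^\delta$ is unbounded for every $0\le\delta<\delta(p_1,p_2)$, but we have not studied the endpoint $\delta=\delta(p_1,p_2)$.

\begin{thebibliography}{99}

\bibitem{BGSY} F. Bernicot, L. Grafakos, L. Song and L. Yan, The bilinear Bochner-Riesz problem, {\it J. Anal. Math.} {\bf 127} (2015), 179--217; arXiv:1212.4018.

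\bibitem{Bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, {\it Geom. Funct. Anal.} {\bf 3} (1993), 107--156.

\bibitem{BG} Yu. Brudnyi and M. Ganzburg, On an extremal problem for polynomials in $n$ variables, {\it Math. USSR Izv.} {\bf 7} (1973), 345--356.

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, Restrictions of the Laplace-Beltrami eigenfunctions to submanifolds, {\it Duke Math. J.} {\bf 138} (2007), 445--486.

\bibitem{Ca} A. Carbery, The boundedness of the maximal Bochner-Riesz operator on $L^4(\R^2)$, {\it Duke Math. J.} {\bf 50} (1983), 409--416.

\bibitem{CGT} A. Carbery, G. Gasper and W. Trebels, Radial Fourier multipliers of $L^p(\R^2)$, {\it Proc. Nat. Acad. Sci. U.S.A.} {\bf 81} (1984), 3254--3255.

\bibitem{CS} S. S. Choudhary and S. Shrivastava, Weak-type $(1,1;\frac12)$-estimate for the bilinear Bochner-Riesz mean at the critical index, arXiv:2611.19337.

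\bibitem{GS} A. Greenleaf and A. Seeger, Fourier integral operators with fold singularities, {\it J. Reine Angew. Math.} {\bf 455} (1994), 35--56.

\bibitem{Hu} R. Hu, $L^p$ norm estimates of eigenfunctions restricted to submanifolds, {\it Forum Math.} {\bf 21} (2009), 1021--1052.

\bibitem{JLV} E. Jeong, S. Lee and A. Vargas, Improved bound for the bilinear Bochner-Riesz operator, {\it Math. Ann.} {\bf 372} (2018), 581--609.

\bibitem{JS} K. Jotsaroop and S. Shrivastava, Maximal estimates for bilinear Bochner-Riesz means, {\it Adv. Math.} {\bf 395} (2022), 108100.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, {\it Amer. J. Math.} {\bf 120} (1998), 955--980.

\bibitem{LRS} S. Lee, K. M. Rogers and A. Seeger, Improved bounds for Stein's square functions, {\it Proc. London Math. Soc.} {\bf 104} (2012), 1198--1234.

\bibitem{LW} H. Liu and M. Wang, Boundedness of the bilinear Bochner-Riesz means in the non-Banach triangle case, {\it Proc. Amer. Math. Soc.} {\bf 148} (2020), 1121--1130.

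\bibitem{OAI} OpenAI, Local smoothing for the Euclidean wave equation, preprint, October 25, 2026, github.com/openai/math.

\bibitem{PS} Y. Pan and C. D. Sogge, Oscillatory integrals associated to folding canonical relations, {\it Colloq. Math.} {\bf 60/61} (1990), 413--419.

\bibitem{Ta} D. Tataru, On the regularity of boundary traces for the wave equation, {\it Ann. Scuola Norm. Sup. Pisa Cl. Sci.} {\bf 26} (1998), 185--206.

\bibitem{Wa} X. Wang, OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective, arXiv:2611.30274.

\bibitem{Wat} G. N. Watson, {\it A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
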